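\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SO}{\mathrm{SO}}

\title{New Bound for the Multidimensional Szemer\'edi Theorem up to Rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every finite set $F\subset\Z^d$, a subset of $\{1,\dots,N\}^d$ with no similar copy of $F$ has density $O(\exp(-(\log\log N)^c))$. The rotation can be taken within $\exp(-\sqrt{\log N})$ of the identity. We obtain bounds of the same shape for real configurations, and for patterns of any length whose coefficients are commuting endomorphisms, uniformly in the coefficients. The proof treats the coordinates of $F$ as indeterminates and rests on an idea of Pilatte: because words in commuting coefficients grow polynomially, a density increment argument can follow all of them at once.
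\end{abstract}

\maketitle

\section{Introduction}

In 2024, Leng, Sah and Sawhney \cite{LSS2} showed that a subset of $[N]=\{1,\dots,N\}$ without $k$-term arithmetic progressions has density $O(\exp(-(\log\log N)^{c}))$, where $c=c(k)>0$. For $k\ge5$, this was the first improvement on the bound of Gowers \cite{Go01}. A recent preprint \cite{OAI} obtains quasipolynomial bounds.

Much less is known in higher dimensions. Furstenberg and Katznelson \cite{FK} proved that dense subsets of $[N]^d$ contain a homothetic copy $x+rF$ of any given finite set $F\subset\Z^d$. For general $F$, the available bounds come from hypergraph regularity \cite{Go07,NRS} and are of Ackermann type. It is a well-known problem to find \emph{reasonable} bounds, meaning bounds with a fixed number of iterated logarithms. They are known for collinear sets, and for three-point sets, where the record is quasipolynomial \cite{JLLOS}.

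The problem has also been studied when $F$ is allowed to rotate. Pilatte \cite{Pi} treated similar triangles, proving a conjecture of Shkredov and Solymosi \cite{SS}. Prendiville \cite{Pr} obtained the density bound $(\log\log N)^{-c}$ for four-term matrix progressions, which include squares. Magyar \cite{Ma} treated simplices in lattices of much larger dimension. To our knowledge, no reasonable bound was available for similar copies of a general set of five points in $\Z^2$, or of a tetrahedron in $\Z^3$. We give one for every configuration in every dimension.

Throughout, $d\ge1$ and $k\ge3$ are fixed, and all constants may depend on $d$ and $k$ only.

\begin{theorem}\label{thm:lattice}
There is $c>0$ such that the following holds for all large $N$. Let $F\subset\Z^d$ be a set of $k$ points with diameter at most $N^{1/\log\log N}$. If $A\subset[N]^d$ and
\[
|A|\ge N^d\exp\big(-(\log\log N)^c\big),
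\]
then $A$ contains a set $x+rOF$, where $r$ is a positive integer, $O\in\SO_d(\Q)$ and $\|O-I\|\le\exp(-\sqrt{\log N})$.
\end{theorem}

\begin{example}
For large $N$, every subset of $[N]^3$ of density $\exp(-(\log\log N)^c)$ contains the eight vertices of a cube, and hence those of a regular tetrahedron.
\end{example}

The coordinates of $F$ need not be rational, or even algebraic.

\begin{theorem}\label{thm:real}
There is $C>0$ such that the following holds. Let $F\subset\R^d$ be a set of $k$ points with diameter $1$ and minimum distance $\sigma$.
\begin{enumerate}
\item Every measurable $A\subset[0,1]^d$ of measure at least $\alpha\in(0,\frac12]$ contains a directly similar copy of $F$ with diameter at least $\sigma^{C\log(2/\alpha)}\exp(-\exp(\log(2/\alpha)^C))$.
\item For every $\chi\ge2$, there is a set of at most $\exp(\exp((\log2\chi)^C))$ points of $\R^d$, every $\chi$-colouring of which contains a monochromatic directly similar copy of $F$.
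\end{enumerate}
\end{theorem}

In dimension one, the method gives a form of Szemer\'edi's theorem that is uniform in the coefficients.

\begin{theorem}\label{thm:groups}
There is $c>0$ such that the following holds for all large primes $p$. Let $G$ be a finite abelian group of order divisible by $p$. Let $T_1,\dots,T_k$ be commuting endomorphisms of $G$ whose pairwise differences are automorphisms. Then every $A\subset G$ of density at least $\exp(-(\log\log p)^c)$ contains $x+T_1r,\dots,x+T_kr$ for some $x\in G$ and $r\in G\setminus\{0\}$.
\end{theorem}

In particular, a subset of $\Z/p\Z$ of this density contains an affine copy of \emph{every} set of $k$ residues. For $k=3$, Pilatte's theorem gives a stronger bound. We know of no earlier reasonable bound that is uniform in the coefficients and valid for all $k$.

All three theorems are specializations of one statement about a generic configuration. Let
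\[
R=\Z[X_{ij}:i\in[k],\,j\in[d]],\qquad V_i=(X_{i1},\dots,X_{id})\in R^d,\qquad \Delta=\prod_{i<i'}|V_i-V_{i'}|^2,
\]
where $|u|^2=u_1^2+\dots+u_d^2$. The degree of $\Delta$ is $b:=k(k-1)$. Let $R_D$ be the group of polynomials of total degree at most $D$, and let $\B(D,L)\subset R_D^d$ consist of the vectors in which every monomial of degree at most $D$ has its coefficient in $[L]$. Thus $\B(D,L)$ is a cube $[L]^n$ of dimension
\begin{equation}\label{eq:growth}
n=d\binom{D+dk}{dk}\le d(D+1)^{dk}.
\end{equation}
We call $t\in R$ \emph{positive} if its coefficients are non-negative and its constant term is non-zero. We call $E\subset R$ \emph{$L$-sparse} if no two of its elements differ by an integer in $[L]$.

\begin{theorem}\label{thm:main}
There is $C\ge1$ such that, for all $\alpha,\theta\in(0,\frac12]$, there are positive integers
\[
D\le C\log(2/\alpha),\qquad L\le\theta^{-\exp(\log(2/\alpha)^C)}
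\]
with the following property. If $E\subset R$ is $L$-sparse and $A\subset\B(D,L)$ has density at least $\alpha$, then $A$ contains the points
\[
x+q\Delta^m t\,OV_i\qquad(i\in[k]).
\]
Here $x\in R^d$, $0\le m\le D$, the polynomial $t$ is positive and not in $E$, the positive integer $q$ has no prime factor exceeding $L$, and $O\in\SO_d(\Q)$ is such that $qO$ is an integer matrix and $\|O-I\|\le\theta$.
\end{theorem}

\begin{remark}
We do not obtain $O=I$ when $d\ge2$. The proof needs the rotated copies of each difference $V_i-V_{i'}$ to span the whole space, so it leaves the problem for homothetic copies open. Our bound is also too weak to handle every set with $\sum\|a\|^{-d}=\infty$.
\end{remark}

\textbf{Overview of the paper.} Section~\ref{sec:applications} derives Theorems~\ref{thm:lattice}, \ref{thm:real} and~\ref{thm:groups} from Theorem~\ref{thm:main}. Section~\ref{sec:box} introduces box norms and proves a concatenation lemma. In Section~\ref{sec:model}, we show that a set with no density increment on any subcube is close, in a Gowers norm, to a function that nowhere exceeds the same density threshold. The one deep input of the paper, the inverse theorem of \cite{LSS1}, is used there. Section~\ref{sec:proof} combines these results into a density increment and iterates it.

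\smallbreak
\textbf{Comparison with earlier proofs.} The usual density increment passes to an arithmetic progression, which multiplication by a general coefficient destroys. For three-term equations, Pilatte \cite{Pi} replaced a Bohr set by the intersection of its images under the coefficients. He observed that the rank stays under control, since commuting maps have only polynomially many words of a given length. We apply this idea to generators instead of frequencies. The cube $\B(D,L)$ has one generator in each coordinate for each word of length at most $D$. The role of the intersection is played by $\Delta R_{D-b}^d$, whose multiples lie in all the groups of directions that arise. Each increment costs $b$ degrees, so $D\ll\log(2/\alpha)$ suffices, and \eqref{eq:growth} makes the dimension polylogarithmic. This is the range in which the inverse theorem can be applied without changing the shape of the bound.

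The second ingredient is an average over rotations, which turns control along lines into control by a full Gowers norm. A qualitative phenomenon of this kind appears in the ergodic work of Ziegler \cite{Zi}. We make it quantitative with the concatenation method of Tao and Ziegler \cite{TZ}, in the form developed by Kuca \cite{Ku} and by Kravitz, Kuca and Leng \cite{KKL}. Section~\ref{sec:model} extends the partition argument of \cite{LSS2} to several variables, and combines it with the minimax proof of the dense model theorem \cite{Go10,RTTV}.

\section{Application to Similar Copies and Generalized Coefficients}\label{sec:applications}

In each proof we evaluate the indeterminates and average over translates. We write $C$, $D$ and $L$ for the quantities in Theorem~\ref{thm:main}, and $n$ for the dimension \eqref{eq:growth}.

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $H$ be the diameter of $F=\{v_1,\dots,v_k\}$, and translate $F$ into $[0,H]^d$. Substituting $v_i$ for $V_i$ gives a map $y\mapsto y(v)$ from $R^d$ to $\Z^d$. Take
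\[
c=\frac1{2C},\qquad\alpha=2^{-d}\exp\big(-(\log\log N)^c\big),\qquad\theta=\exp(-\sqrt{\log N}).
\]
For large $N$, we have $L\le\exp((\log N)^{3/4})$ and $D=o(\log\log N)$. Hence $nLH^D\le N$, and $y(v)\in[0,N]^d$ for all $y\in\B(D,L)$.

If $x_0$ is uniform in $\{1-N,\dots,N\}^d$, then each $x_0+y(v)$ lies in $A$ with probability $|A|/(2N)^d\ge\alpha$. So for some $x_0$, the set $\{y\in\B(D,L):x_0+y(v)\in A\}$ has density at least $\alpha$. Apply Theorem~\ref{thm:main} to it, with $E=\emptyset$, and evaluate. We get a copy of $F$ with ratio $r=q\Delta(v)^mt(v)$. This is a positive integer, because the $v_i$ are distinct and have non-negative coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Translate $F$ into $[0,1]^d$, and take $\theta=\frac12$ and $E=\emptyset$. Then $y(v)\in[0,nL]^d$ for $y\in\B(D,L)$, and $t(v)\ge1$ for positive $t$.

For (1), use Theorem~\ref{thm:main} with density $2^{-d}\alpha$. Averaging over $x_0\in[-1,1]^d$, we find $x_0$ such that $x_0+y(v)/(nL)\in A$ for at least this proportion of $y\in\B(D,L)$. The resulting copy has diameter $q\Delta(v)^mt(v)/(nL)\ge\sigma^{bD}/(nL)$, which is of the required size.

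For (2), use density $1/\chi$. The set $\{y(v):y\in\B(D,L)\}$ has at most $L^n$ points. Pull a colouring of it back to $\B(D,L)$, and apply Theorem~\ref{thm:main} to the largest colour class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Take $d=1$, $\theta=\frac12$, $c=1/(2C)$ and $\alpha=\exp(-(\log\log p)^c)$, so that $L<p$ for large $p$. Let $g\in G$ have order $p$. Since the $T_i$ commute, $y(T)=y(T_1,\dots,T_k)$ is a well-defined endomorphism for $y\in R$. The set $E=\{t:t(T)g=0\}$ is $L$-sparse.

For some $x_0\in G$, the set $\{y\in\B(D,L):x_0+y(T)g\in A\}$ has density at least $\alpha$. Theorem~\ref{thm:main}, in which $O=1$, gives the pattern with $r=q\Delta(T)^mt(T)g$. The element $t(T)g$ has order $p$, the map $\Delta(T)$ is invertible and $p\nmid q$. Therefore $r\ne0$.
\end{proof}

\section{Notation and Box Norms}\label{sec:box}

All functions in this section are real-valued, and a \emph{bounded} function takes values in $[-1,1]$.

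\begin{notation}[Box norms]
For a function $H$ on a product of $s\ge1$ finite probability spaces, set
\[
\|H\|_\square^{2^s}=\E_{y^0,y^1}\prod_{\omega\in\{0,1\}^s}H(y_1^{\omega_1},\dots,y_s^{\omega_s}).
\]
We use the Gowers--Cauchy--Schwarz inequality in the following form: if each $b_j$ is bounded and does not depend on $y_j$, then
\begin{equation}\label{eq:gcs}
\big|\E_y\,H(y)\,b_1(y)\cdots b_s(y)\big|\le\|H\|_\square.
\end{equation}
Let $\mu_1,\dots,\mu_s$ be probability measures on a finite abelian group $G$, which we call \emph{directions}. For $f:G\to\R$, define
\[
[f]_{\mu_1,\dots,\mu_s}=\E_{x\in G}\|H_x\|_\square^{2^s},\qquad H_x(y_1,\dots,y_s)=f(x+y_1+\dots+y_s),\quad y_j\sim\mu_j.
\]
This is non-negative and symmetric in the directions. When they are all uniform, it equals $\|f\|_{U^s(G)}^{2^s}$.
\end{notation}

Write $\partial_hf(x)=f(x)f(x+h)$, and let $\mu^\circ$ be the law of the difference of two independent samples from $\mu$. Then
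\begin{equation}\label{eq:derivative}
[f]_{\mu_1,\dots,\mu_s}=\E_{h_j\sim\mu_j^\circ}\E_x\,\partial_{h_1}\cdots\partial_{h_s}f(x)=\E_{h_2,\dots,h_s}\big\|(\partial_{h_2}\cdots\partial_{h_s}f)*\mu_1\big\|_2^2.
\end{equation}
Here $*\,\mu$ denotes averaging over translates by $\mu$. For bounded functions $f_\omega$, a change of variable in $x$ and \eqref{eq:gcs} give
\begin{equation}\label{eq:gcs2}
\Big|\E_x\E_{h_j\sim\mu_j^\circ}\prod_{\omega\in\{0,1\}^s}f_\omega(x+\omega\cdot h)\Big|^{2^s}\le[f_0]_{\mu_1,\dots,\mu_s}.
\end{equation}

\begin{lemma}\label{lem:monotone}
For bounded $f$ and directions $\nu_1,\dots,\nu_s,\beta$, we have
\[
[f]_{\nu_1,\dots,\nu_s}\le[f]_{\beta,\dots,\beta}+2\sum_{j=1}^s\|\nu_j-\nu_j*\beta\|_1,
\]
where $\|\cdot\|_1$ is the total variation norm.
\end{lemma}

\begin{proof}
Replacing $\nu_j$ by $\nu_j*\beta$ changes the left side by at most $2\|\nu_j-\nu_j*\beta\|_1$. Replacing $\nu_j*\beta$ by $\beta$ cannot decrease it, by \eqref{eq:derivative}, since averaging contracts the $L^2$ norm.
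\end{proof}

The next lemma is a version of the concatenation results in \cite{Ku,KKL}. We include the proof, which follows their method.

\begin{lemma}[Concatenation]\label{lem:concat}
Let $s_0\ge1$ and let $\ell$ be a power of two. There are integers $s\ge s_0$, $p$ and $C$, depending only on $s_0$ and $\ell$, with the following property. Let $\mu_1(a),\dots,\mu_{s_0}(a)$ be directions depending on a point $a$ of a finite probability space. Then, for bounded $f$,
\[
\big(\E_a[f]_{\mu_1(a),\dots,\mu_{s_0}(a)}\big)^C\le\E_{a_1,\dots,a_p}[f]_{\nu_1,\dots,\nu_s}.
\]
Each $\nu_i$ has the form $\mu_j(a_{i_1})*\dots*\mu_j(a_{i_\ell})$, with a single $j$ and distinct indices $i_1,\dots,i_\ell$. The choices of $j$ and of the indices depend only on $s_0$ and $\ell$.
\end{lemma}

\begin{proof}
We first show that, for a direction $\mu(a)$ and a list $\rho(a)$ of $r\ge0$ further directions,
\begin{equation}\label{eq:basic}
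\big(\E_a[f]_{\mu(a),\rho(a)}\big)^{2^{2r+1}}\le\E_{a,a'}[f]_{\mu(a)*\mu(a'),\,\rho(a),\,\rho(a')}.
\end{equation}
With $h\sim\mu(a)^\circ$ and $z_i\sim\rho_i(a)^\circ$, the average on the left is
\[
\E_xf(x)\,\E_{a,h,z}\,f(x+h)\prod_{\omega\in\{0,1\}^r\setminus\{0\}}\partial_hf(x+\omega\cdot z).
\]
By Cauchy--Schwarz in $x$, its square is at most
\[
\E_{a,a',h,h'}\,\E_{x,z,z'}\,f(x+h)f(x+h')\prod_{\omega\ne0}\partial_hf(x+\omega\cdot z)\prod_{\omega\ne0}\partial_{h'}f(x+\omega\cdot z').
\]
Note that $h'-h$ has law $(\mu(a)*\mu(a'))^\circ$. This proves \eqref{eq:basic} if $r=0$. Otherwise, fix $a,a',h,h'$ and apply \eqref{eq:gcs2} in the $2r$ variables $z,z'$. The inner average is at most $[\partial_{h'-h}f]_{\rho(a),\rho(a')}^{1/2^{2r}}$. Jensen's inequality and \eqref{eq:derivative} give \eqref{eq:basic}.

Next we treat $\ell=2$, in a stronger form. We allow a bounded number of additional directions $\pi_i(a)$ on the left, and we allow each direction on the right to be either $\pi_i(a_{i_1})$ or $\mu_j(a_{i_1})*\mu_j(a_{i_2})$ with $i_1\ne i_2$. Call directions of these two forms \emph{finished}. The constants and the choices of indices may now depend on the number of $\pi_i$ as well. We use induction on $s_0$, the case $s_0=0$ being trivial.

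Apply \eqref{eq:basic} to $\mu_1$. The resulting list consists of finished directions, the directions $\mu_2(a),\dots,\mu_{s_0}(a)$, and the directions $\mu_2(a'),\dots,\mu_{s_0}(a')$. Fix $a'$ and $h_j\sim\mu_j(a')^\circ$ for $2\le j\le s_0$. Apply the induction hypothesis in the variable $a$ to the function $\partial_{h_2}\cdots\partial_{h_{s_0}}f$, with the finished directions as the additional ones. Then average over $a'$ and the $h_j$ by Jensen's inequality. A finished direction stays finished when $a$ is replaced by a new variable, so the only unfinished directions are now $\mu_2(a'),\dots,\mu_{s_0}(a')$. Fix all variables other than $a'$, and apply the induction hypothesis in $a'$. This completes the induction.

For general $\ell$, apply the case $\ell=2$ repeatedly, each time regarding the whole tuple of variables as a single point of the product space.
\end{proof}

\section{Dense Models on Cubes}\label{sec:model}

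In this section $s\ge2$ is fixed, and constants depend only on $s$.

\begin{notation}
A \emph{subcube} of $[L]^n$ of side $L'\ge2$ is a subset of the form $y+q[L']^n$, with $y\in\Z^n$ and $q\in[L]$. The step $q$ is the same in all coordinates.

For $f:[N]\to\R$, let $\tilde f$ be its extension by zero to $\Z/2^sN\Z$. As usual, $\|f\|_{U^s[N]}=\|\tilde f\|_{U^s}/\|\tilde\ind_{[N]}\|_{U^s}$, which is at least $\|\tilde f\|_{U^s}$. The affine map $\iota(y)=1+\sum_j(y_j-1)L^{j-1}$ is a bijection from $[L]^n$ to $[L^n]$. For $f:[L]^n\to\R$, we put $\|f\|_{U^s}=\|f\circ\iota^{-1}\|_{U^s[L^n]}$.
\end{notation}

We quote two results. The first is the inverse theorem of Leng, Sah and Sawhney.

\begin{theorem}[{\cite[Theorem~1.2]{LSS1}}]\label{thm:inverse}
For $\eta\in(0,\frac12)$ there is $\Theta\le\log(2/\eta)^{O(1)}$ such that the following holds. Let $f:[N]\to[-1,1]$ satisfy $\|f\|_{U^s[N]}\ge\eta$. Then there are a nilmanifold $\mathsf G/\Gamma$ of degree $s-1$, dimension at most $\Theta$ and complexity at most $e^\Theta$, a polynomial sequence $\mathsf g$, and an $e^\Theta$-Lipschitz function $\Phi$ with $|\Phi|\le1$, such that
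\[
\big|\E_{y\in[N]}f(y)\overline{\Phi(\mathsf g(y)\Gamma)}\big|\ge e^{-\Theta}.
\]
\end{theorem}

We may assume that $\Theta\ge\max(2,\log(2/\eta))$. The second result is Schmidt's recurrence theorem \cite{Sc}, with the dependence on the dimension given in \cite[Section~2]{LSS2}.

\begin{theorem}\label{thm:schmidt}
For each $r\ge1$ there is $c_r>0$ such that, for all $\xi_1,\dots,\xi_m\in\R$ and $N\ge1$, some $q\in[N]$ satisfies $\max_i\|q^r\xi_i\|_{\R/\Z}\ll_rmN^{-c_r/m^2}$.
\end{theorem}

Let $\psi$ denote the Mal'cev coordinates of a nilmanifold as in Theorem~\ref{thm:inverse}, adapted to its filtration $\mathsf G=\mathsf G_1\supset\mathsf G_2\supset\cdots$. Each coordinate has a \emph{level} in $[s-1]$, and $\mathsf G_j$ is the set on which the coordinates of level less than $j$ vanish. We need three standard facts \cite[Sections~2 and~6, Appendix~A]{GT}.
\begin{itemize}
\item[(N1)] $\Gamma$ is the set of points with integer coordinates. Right multiplication by $\gamma\in\mathsf G_j$ fixes the coordinates of level less than $j$, and adds $\psi(\gamma)$ to those of level $j$.
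\item[(N2)] A map $\Z^n\to\mathsf G$ is polynomial exactly when each coordinate of level $j$ is a real polynomial of degree at most $j$. Such maps form a group under pointwise multiplication.
\item[(N3)] If all coordinates of $x$ and $y$ lie in $[-2,2]$, then the distance from $x\Gamma$ to $y\Gamma$ is at most $\exp(\Theta^{O(1)})\|\psi(x)-\psi(y)\|_\infty$. For the dependence on the dimension, see \cite[Appendix~B]{Le}.
\end{itemize}

Let $\mathcal N$ consist of the constant functions $\pm1$ on $[L]^n$, together with the real and imaginary parts of the functions $\pm\Phi(\mathsf g(\iota(y))\Gamma)$ allowed in Theorem~\ref{thm:inverse}. By (N2), each map $\mathsf g\circ\iota$ is polynomial on $\Z^n$.

\begin{lemma}\label{lem:flatten}
There is $C>0$ such that the following holds. Let $\phi_1,\dots,\phi_T\in\mathcal N$, let $L'\ge C$, and suppose that $L\ge(L')^{(Tn\Theta)^C}$. Then all but a proportion $C/L'$ of $[L]^n$ can be partitioned into subcubes of side $L'$, on each of which every $\phi_i$ varies by at most $\exp(\Theta^C)/L'$.
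\end{lemma}

\begin{proof}
We begin with a step that lowers degrees. Let $P_1,\dots,P_m$ be real polynomials in $n$ variables of degree at most $r$, where $1\le r<s$. Let $\Lambda'\ge2$ and $\Lambda\ge(\Lambda')^{(2mn)^{C'}}$, with $C'$ a large constant. There are at most $mn^r$ coefficients $\xi$ of degree $r$. By Theorem~\ref{thm:schmidt}, there is $q\le\Lambda^{1/2}$ with
\[
\|q^r\xi\|_{\R/\Z}\le n^{-r}(\Lambda')^{-r-1}
\]
for all of them. Partition $[\Lambda]^n$ into subcubes $y+q[\Lambda']^n$, leaving out a proportion at most $nq\Lambda'/\Lambda\le1/\Lambda'$. On each subcube,
\[
P_i(y+qz)=I_i(z)+P_i'(z)+O(1/\Lambda')\qquad(z\in[\Lambda']^n),
\]
where $I_i$ has integer coefficients and degree at most $r$, and $\deg P_i'\le r-1$.

Now consider the polynomial maps $\mathsf g$ underlying $\phi_1,\dots,\phi_T$. They have at most $T\Theta$ coordinates in total. We treat the levels $j=1,\dots,s-1$ in turn. On each current subcube, apply the step above $j$ times to the coordinates of level $j$. On each new subcube, such a coordinate is the sum of an integer polynomial $I(z)$ of degree at most $j$, a constant in $[0,1)$, and an error $O(1/L')$.

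For each map $\mathsf g$, let $\gamma(z)$ have coordinates $-I(z)$ at level $j$ and zero at the other levels. By (N1) and (N2), $\gamma$ is a polynomial map with values in $\Gamma\cap\mathsf G_j$. Replace $\mathsf g$ by the polynomial map $\mathsf g\gamma$. This changes neither the point $\mathsf g\Gamma$ nor the coordinates of lower level, and it puts those of level $j$ within $O(1/L')$ of constants in $[0,1)$.

The step is used fewer than $s^2$ times, so the hypothesis on $L$ allows us to choose successive sides ending with $L'$. At the end, all coordinates are within $O(1/L')$ of constants in $[0,1)$ on each subcube. We conclude by (N3) and the Lipschitz bound.
\end{proof}

\begin{proposition}\label{prop:model}
There is $C>0$ such that the following holds. Let $\eta\in(0,\frac12)$, $\alpha'\in(0,1]$ and $W=\exp((n+\log(2/\eta))^C)$. Suppose that $L'\ge W$ and $L\ge(L')^W$. If $A\subset[L]^n$ has density at most $\alpha'$ on every subcube of side $L'$, then there is $g:[L]^n\to[0,\alpha']$ with
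\[
\|\ind_A-g\|_{U^s}\le\eta\qquad\text{and}\qquad|\E(\ind_A-g)|\le\eta.
\]
\end{proposition}

\begin{proof}
Put $\eps=e^{-\Theta}/2\le\eta$, and use the normalized inner product on $[L]^n$. By Theorem~\ref{thm:inverse} and the definition of $\mathcal N$, it is enough to find $g$ such that $\langle\ind_A-g,\phi\rangle\le\eps/2$ for all $\phi\in\mathcal N$. By the minimax theorem, it suffices to find such a $g$ separately for each $\phi$ in the closed convex hull of $\mathcal N$.

Given $\phi$, take $g=\alpha'\ind_{\phi>0}$ and write $\phi_+=\max(\phi,0)$. Then
\[
\langle\ind_A-g,\phi\rangle\le\langle\ind_A-\alpha',\phi_+\rangle.
\]
By random sampling, there is an average $\phi'$ of $T=\lceil100\eps^{-2}\rceil$ elements of $\mathcal N$ with $\E|\phi-\phi'|\le\eps/5$. If $C$ is large, Lemma~\ref{lem:flatten} partitions all but a proportion $\eps/10$ of $[L]^n$ into subcubes of side $L'$ on which $\phi'_+$ varies by at most $\eps/10$. On each of them, $\ind_A-\alpha'$ has non-positive mean, so $(\ind_A-\alpha')\phi'_+$ has mean at most $\eps/10$. Hence
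\[
\langle\ind_A-\alpha',\phi_+\rangle\le\eps/5+\eps/10+\eps/10<\eps/2.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first construct the family of rotations. For a polynomial, or a vector of polynomials, $\|\cdot\|_\infty$ is the largest absolute value of a coefficient. Let $\ell$ be the least power of two with $\ell\ge d^2$.

Given an integer $M\ge2$ and $\theta\in(0,\frac12]$, put $B=\lceil2dM/\theta\rceil$. Let $\mathcal K$ be the set of skew-symmetric $d\times d$ matrices whose entries above the diagonal lie in $[M]$, and define
\[
S(K)=(BI+K)\operatorname{adj}(BI-K).
\]
This is an integer matrix with entries of size $B^{O(1)}$. It equals $qO$, where $q=\det(BI-K)$ is a positive integer and $O=(BI+K)(BI-K)^{-1}\in\SO_d(\Q)$ is a Cayley transform. Since $O-I=2K(BI-K)^{-1}$, we have $\|O-I\|\le2dM/B\le\theta$ for $K\in\mathcal K$.

\begin{lemma}\label{lem:rotations}
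There is a positive integer $Q\le B^{M^{O(1)}}$ such that all but a proportion $O(1/M)$ of the tuples $(K_1,\dots,K_\ell)\in\mathcal K^\ell$ have the following property. For all $D\ge b$, all $u=V_i-V_{i'}$ with $i\ne i'$, and all $y\in R_{D-b}^d$, we can write
\[
Q\Delta y=\sum_{a=1}^\ell t_aS(K_a)u,\qquad t_a\in R_{D-1},\qquad\|t_a\|_\infty\le QB^{O(1)}\|y\|_\infty.
\]
\end{lemma}

\begin{proof}
Cayley transforms of real skew-symmetric matrices are dense in $\SO_d(\R)$. So the matrices $S(K)$, for real skew-symmetric $K$, span the same real space $\mathcal A$ as $\SO_d(\R)$. We claim that $\mathcal A$ contains integer matrices $E_{jj'}$, depending only on $d$, such that
\begin{equation}\label{eq:span}
\sum_{j'=1}^du_{j'}E_{jj'}u=|u|^2e_j\qquad(j\in[d])
\end{equation}
identically in $u$. For $d=1$ this is clear. For $d=2$, let $\rho$ be the rotation by $\pi/2$. Then $u_1u-u_2\rho u=|u|^2e_1$ and $u_2u+u_1\rho u=|u|^2e_2$. For $d\ge3$, the diagonal sign matrices of determinant one span all diagonal matrices. Multiplying by signed permutation matrices shows that $\mathcal A$ contains every matrix, and we take $E_{jj'}=e_je_{j'}^{\mathsf T}$.

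Let $\ell_0=\dim\mathcal A\le\ell$, and choose $\ell_0$ matrix entries that form coordinates on $\mathcal A$. Let $P$ be the determinant of $S(K_1),\dots,S(K_{\ell_0})$ in these coordinates. It is a non-zero polynomial of bounded degree in the entries of the $K_a$. By the Schwartz--Zippel lemma, it vanishes on a proportion $O(1/M)$ of the tuples from $\mathcal K$. Let $Q$ be the product of the non-zero values of $|P|$ on $\mathcal K^{\ell_0}$, so that $Q\le B^{M^{O(1)}}$.

When $P\ne0$, Cramer's rule gives $QE_{jj'}=\sum_ac_{ajj'}S(K_a)$, with integers $|c_{ajj'}|\le QB^{O(1)}$. By \eqref{eq:span}, we may take
\[
t_a=\frac{\Delta}{|u|^2}\sum_{j,j'}c_{ajj'}\,y_ju_{j'}.
\]
This is a polynomial of degree at most $(b-2)+(D-b)+1=D-1$, with coefficients of the required size.
\end{proof}

We can now prove the density increment. It returns a cube of the same kind, with $b$ fewer degrees.

\begin{proposition}\label{prop:increment}
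There is $C>0$ such that the following holds. Let $\alpha\in(0,1]$, $\theta\in(0,\frac12]$ and $D\ge b$, and suppose that
\[
W\ge\exp\big((D+\log(2/\alpha))^C\big),\qquad L'\ge\theta^{-W},\qquad L\ge(L')^W.
\]
Let $E\subset R$ be $L$-sparse, and let $A\subset\B(D,L)$ have density at least $\alpha$. Then either
\begin{enumerate}
\item (a copy) $A$ contains $x+qt\,OV_i$ for all $i\in[k]$, where $x\in R^d$, $q\in[L]$, $t\notin E$ is positive, $O\in\SO_d(\Q)$, $qO$ is an integer matrix and $\|O-I\|\le\theta$; or
\item (density increment) $A$ has density greater than $(1+\frac1{4k})\alpha$ on a subset of $\B(D,L)$ of the form $x+q\Delta\B(D-b,L')$, with $q\in[L]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that (2) fails. Let $n$ and $n'\le n$ be the dimensions of $\B(D,L)$ and $\B(D-b,L)$. Let $s\ge2$ be given by Lemma~\ref{lem:concat} for $s_0=k-1$ and our $\ell$. Put
\[
\delta=c_0\alpha^{C_0},\qquad M=\lceil1/\delta\rceil,\qquad J=\lceil sn/\delta\rceil,\qquad\eta=\delta\,(2^sJ^n)^{-2s}.
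\]
The constants $c_0$ and $C_0$ are chosen at the end, and the implied constants in $O(\delta)$ do not depend on them. Let $B$, $\mathcal K$ and $Q$ be as above. By \eqref{eq:growth},
\begin{equation}\label{eq:polylog}
n+\log(2/\eta)\le(D+\log(2/\alpha))^{O(1)}.
\end{equation}
Taking $C$ large, we may assume that $n$, $J$, $Q$, $1/\delta$ and all the factors $B^{O(1)}$ below are at most $L^{1/100}$. We use the three scales
\[
N_1=\lfloor L^{1/2}\rfloor,\qquad N_2=\lfloor L^{1/8}\rfloor,\qquad N_3=JN_2.
\]

Identify $\B(D,L)$ with the group $G=R_D^d/LR_D^d$. Let $\tau$ be the uniform measure on the elements of $R_{D-1}$ with all coefficients in $[N_1]$. For bounded functions on $G$, define
\[
T(f_1,\dots,f_k)=\E_{K\in\mathcal K}\,\E_{x\in G}\,\E_t\prod_{i=1}^kf_i\big(x+tS(K)V_i\big),
\]
where $t$ is the sum of $k-1$ independent samples from $\tau$. Let $\beta$ be the law in $G$ of $Q\Delta y$, for $y$ uniform in $\B(D-b,N_2)$.

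\medbreak\textbf{Controlling the count.} We claim that there is $C_1=O(1)$ such that, for each $i$,
\begin{equation}\label{eq:control}
|T(f_1,\dots,f_k)|^{C_1}\le[f_i]_{\beta,\dots,\beta}+O(\delta),
\end{equation}
with $s$ copies of $\beta$. Write $t=\sum_{j\ne i}t_j$, and replace $x$ by $x-\sum_{j\ne i}t_jS(K)V_j$. The argument of $f_{i'}$ becomes
\[
x+\sum_{j\ne i}t_jS(K)(V_{i'}-V_j),
\]
which does not involve $t_{i'}$ when $i'\ne i$. Let $\mu_j(K)$ be the law of $t_jS(K)(V_i-V_j)$. By \eqref{eq:gcs} and Jensen's inequality,
\[
|T(f_1,\dots,f_k)|^{2^{k-1}}\le\E_K[f_i]_{(\mu_j(K))_{j\ne i}}.
\]
Lemma~\ref{lem:concat} bounds a fixed power of this by an average of $[f_i]_{\nu_1,\dots,\nu_s}$. Each direction here is of the form $\nu=\mu_j(K_1)*\dots*\mu_j(K_\ell)$, with $K_1,\dots,K_\ell$ independent and uniform.

Outside an event of probability $O(1/M)=O(\delta)$, all $s$ of these tuples have the property in Lemma~\ref{lem:rotations}. In that case, a translation of $\nu$ by an element of the support of $\beta$ is induced by translating each of the $\ell$ samples from $\tau$ by an element of $R_{D-1}$ with coefficients at most $QB^{O(1)}N_2$. Therefore
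\[
\|\nu-\nu*\beta\|_1\ll nQB^{O(1)}N_2/N_1\ll\delta,
\]
and \eqref{eq:control} follows from Lemma~\ref{lem:monotone}.

\medbreak\textbf{Building a model.} Partition $R_D^d$ into translates of $Q\Delta\B(D-b,N_3)$, by tiling each coset of the subgroup $Q\Delta R_{D-b}^d$. Call a tile \emph{interior} if it lies in $\B(D,L)$. Tiles have diameter $O(QN_3)$, so the interior ones cover all but a proportion $O(nQN_3/L)=O(\delta)$ of $\B(D,L)$.

Each tile is a copy of $[N_3]^{n'}$. Its subcubes of side $L'$ have the form $x+qQ\Delta\B(D-b,L')$, with $qQ\le N_3Q\le L$. Since (2) fails, $A$ has density at most
\[
\alpha'=\min\big(1,(1+\tfrac1{4k})\alpha\big)
\]
on every such subcube of an interior tile. By \eqref{eq:polylog} and $N_3\ge(L')^{W/9}$, Proposition~\ref{prop:model} applies to each interior tile if $C$ is large. Glue the resulting functions together, and extend by zero, to obtain $g:G\to[0,\alpha']$. Then $\E g\ge\alpha-O(\delta)$, and $h=\ind_A-g$ has $U^s$ norm at most $\eta$ on each interior tile. We claim that
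\begin{equation}\label{eq:small}
[h]_{\beta,\dots,\beta}=O(\delta).
\end{equation}

The left side is $\E_x\|H_x\|_\square^{2^s}$, where
\[
H_x(y_1,\dots,y_s)=h\big(x+Q\Delta(y_1+\dots+y_s)\big),\qquad y_j\in\B(D-b,N_2).
\]
For all but a proportion $sn/J+O(\delta)=O(\delta)$ of the points $x$, all these arguments lie in the same interior tile as $x$. Fix such an $x$. Let $\tilde h$ be the restriction of $h$ to this tile, transferred by $\iota$ to $\Z/\tilde N\Z$ and extended by zero, where $\tilde N=2^sN_3^{n'}$. Since $\iota$ is affine, $H_x$ becomes the restriction of $\tilde h(z_0+z_1+\dots+z_s)$ to $(z_1,\dots,z_s)\in Y^s$, for a fixed $z_0$ and a set $Y$ of size $N_2^{n'}$. Thus
\[
\|H_x\|_\square^{2^s}=\Big(\frac{\tilde N}{|Y|}\Big)^{2s}\Big\|\tilde h(z_0+\dots+z_s)\prod_{j=1}^s\ind_Y(z_j)\Big\|_\square^{2^s}\le(2^sJ^n)^{2s}\|\tilde h\|_{U^s}\le\delta.
\]
For the first inequality, expand the box norm and fix the variables $z^1$. As $s\ge2$, every factor except one copy of $\tilde h$ omits one of $z_1^0,\dots,z_s^0$, so \eqref{eq:gcs} applies. This proves \eqref{eq:small}.

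\medbreak\textbf{Finding a copy.} If $\delta$ is small enough, then $\alpha'-\E g\le\alpha/(2k)$. Each point $x+tS(K)V_i$ is uniform in $G$. The inequality $\prod_i(1-u_i)\ge1-\sum_iu_i$ for $u_i\in[0,1]$ therefore gives
\[
T(g,\dots,g)\ge(\alpha')^k-k(\alpha')^{k-1}(\alpha'-\E g)\ge\alpha^k/2.
\]
Replace $g$ by $\ind_A$ one argument at a time. By \eqref{eq:control} and \eqref{eq:small},
\[
T(\ind_A,\dots,\ind_A)\ge\alpha^k/2-O(\delta^{1/C_1}).
\]

Two kinds of terms must be discarded. First, some $x+tS(K)V_i$ may leave $\B(D,L)$ before reduction modulo $L$. This has probability $O(nN_1B^{O(1)}/L)=O(\delta)$. Secondly, $t$ may lie in $E$. Conditioning on everything except the constant term of one sample shows that this has probability at most $1/N_1=O(\delta)$.

With $C_0=kC_1$ and $c_0$ small, some term remains. Its $t$ is positive, and $S(K)=qO$ with $q\le B^{O(1)}\le L$. So (1) holds.
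\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m_0$ be the least integer with $(1+\frac1{4k})^{m_0}\alpha\ge1$, so that $1\le m_0\ll\log(2/\alpha)$. With $C$ as in Proposition~\ref{prop:increment}, put
\[
D=bm_0,\qquad W=\big\lceil\exp\big((D+\log(2/\alpha))^C\big)\big\rceil,\qquad L_{m_0}=\lceil\theta^{-W}\rceil,\qquad L_m=L_{m+1}^W\quad(0\le m<m_0).
\]
Take $L=L_0$. Then $L\le\theta^{-2W^{m_0+1}}$ and $2W^{m_0+1}\le\exp(\log(2/\alpha)^{O(1)})$, as the theorem requires.

\medbreak\textbf{Iterative construction.} We construct $x_m\in R^d$ and positive integers $q_m$, with no prime factor exceeding $L$, such that
\[
A_m=\{y\in\B(D-bm,L_m):x_m+q_m\Delta^my\in A\}
\]
has density at least $\alpha_m=(1+\frac1{4k})^m\alpha$. We start from $x_0=0$ and $q_0=1$. For $m<m_0$, we have $D-bm\ge b$ and $\alpha\le\alpha_m<1$, and $E$ is $L_m$-sparse. So Proposition~\ref{prop:increment} applies to $A_m$, with sides $L_m$ and $L_{m+1}$. In case (1) we stop. In case (2), with parameters $x$ and $q$, we set $x_{m+1}=x_m+q_m\Delta^mx$ and $q_{m+1}=q_mq$.

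\medbreak\textbf{Concluding the proof.} Case (2) cannot occur for $m=m_0-1$, since it would give a density greater than $\alpha_{m_0}\ge1$. Hence case (1) occurs for some $m<m_0$, and $A_m$ contains points $x+qt\,OV_i$. Their images
\[
(x_m+q_m\Delta^mx)+q_mq\,\Delta^mt\,OV_i\qquad(i\in[k])
\]
lie in $A$ and have the required form.
\end{proof}

\end{document}
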